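\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem*{rethmA}{Theorem 1}
\newtheorem*{rethmB}{Theorem 2}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\post}{\mathsf{R}^{\mathrm{post}}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\Val}{\mathsf{Val}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\zo}{\{0,1\}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\disc}{disc}

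\title{On removing the promise from quantum and classical\\ communication problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Most separations in communication complexity were first proved for partial functions, that is, under a promise on the inputs. We give a general way to remove the promise that adds no interaction and does not make the answer classically verifiable. Let $\post$ denote two-way classical communication complexity with postselection, which lower bounds the usual randomized complexity, and let $\PP$ denote the logarithm of the inverse discrepancy. We show:
\begin{enumerate}
\item If the promise of a partial function $f$ has a circuit of size $S$, then there is a total function $F$ that is computed by any protocol for $f$ together with one simultaneous classical message of $O(\log S)$ bits from each player, using public coins. It satisfies
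\[\post(f)=O(\post(F)+\log S),\qquad \PP(f)=O(\PP(F)+\log S).\]
\item There is a total Boolean function on $n$ bits that two players sharing $O(\log n)$ EPR pairs can compute by sending $O(\log n)$ classical bits to a referee, simultaneously. Without entanglement, classical players need $n^{\Omega(1)}$ bits, even with unlimited interaction and postselection, and even with the help of a prover.
\item There is a total Boolean function with Arthur--Merlin complexity $O(\log n)$ and discrepancy $2^{-n^{\Omega(1)}}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

In two-party communication complexity, Alice holds $x\in\X$, Bob holds $y\in\Y$, and they wish to compute $f(x,y)$. They may interact freely (the two-way model), Alice may send a single message to Bob (the one-way model), or each may send a single message to a referee who sees no input (the simultaneous model). A function is \emph{total} if it is defined on all of $\X\times\Y$. Otherwise it is \emph{partial}, and the players are promised an input on which it is defined.

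The distinction matters greatly in query complexity, where quantum algorithms give exponential savings for partial functions but only polynomial savings for total ones. Boddu, Jain and Lin~\cite{BJL23} studied the corresponding question for one-way communication. They showed that a quantum message can be replaced by a classical one under any product distribution, and they highlighted the worst-case relation between the two models for total functions as a long-standing open problem.

In this paper we ask more generally when a promise is needed for a separation. For a wide class of lower bounds we find that it is not needed, even when the efficient protocol has no interaction at all.

We write $\sfR(f)$ for two-way randomized complexity and $\sfQ^1(f)$ for one-way quantum complexity. We write $\sfR^{\|,*}(f)$ for the complexity of simultaneous \emph{classical} messages from players who share entanglement. The measure $\post(f)$ allows two-way classical protocols to abort with probability close to $1$. Precise definitions are in Section~\ref{sec:prelim}.

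\subsection*{Previous results}

For partial functions, exponential quantum advantages are known for two-way protocols~\cite{Raz99} and for one-way protocols~\cite{GKKRW07}. Two-way classical communication is exponentially outperformed by one quantum message~\cite{KR11}, and by simultaneous messages from entangled players~\cite{Gav16,GRT21,GMPY25}.

For total functions, the first exponential quantum advantage is due to Gavinsky~\cite{Gav26a} and uses two quantum messages. Le Gall~\cite{LG26} improved it and gave a general conversion from partial to total functions. This conversion combines lookup functions, also known as cheat sheets~\cite{ABK16,ABB16}, with fully linear PCPs~\cite{BBC19}. In a lookup construction the players first learn an address and then check a certificate stored there. This has two consequences: the check costs a round, and a prover who names the address can convince classical players. Hasegawa and Le Gall~\cite{HL26} and Anselm et al.~\cite{ADGG26} ask whether the extra round can be avoided.

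Two recent results concern total functions without interaction. Anselm, Kundu, Lalonde and Nayak~\cite{AKLN26} separate one-way communication with and without entanglement exponentially. Gavinsky~\cite{Gav26b} gives a function with simultaneous complexity $O(\sqrt n)$, using either quantum messages or entanglement, and randomized one-way complexity $\Omega(n)$. To our knowledge, no exponential gap between $\sfR^{\|,*}$ and $\sfR$ was known for a total function. Nor do we know of an earlier total function that is easy for quantum protocols but hard for Merlin--Arthur protocols.

On the classical side, Klauck~\cite{Kla11} found a partial function with small Arthur--Merlin complexity and exponentially small discrepancy. We know of no earlier total function with these properties.

\subsection*{Our results}

Let $f$ be a partial Boolean function on $\X=\Y=\zo^n$. We say that $f$ has \emph{promise size} $S\ge n$ if there are maps $u,v$ into bit strings and a circuit $C$ of size $S$ such that $C(u(x),v(y))=1$ exactly when $f(x,y)$ is defined. The maps $u,v$ need not be efficient.

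\begin{thm}\label{thm:main}
Let $f$ have promise size $S$. There are a set $\cA$ with $\log|\cA|=\poly(S)$ and a total Boolean function $\Val$ on $(\X\times\cA)\times(\Y\times\cA)$ with the following properties.
\begin{enumerate}
\item If $\Val((x,\va),(y,\vb))=1$, then $f(x,y)$ is defined.
\item $\Val$ has a simultaneous classical protocol with $O(\log S)$ bits of communication and of public randomness, and error at most $1/50$.
\item Let $F$ be the total function that equals $f(x,y)$ when $\Val=1$ and equals $0$ otherwise. Then
\[\post(f)=O(\post(F)+\log S),\qquad \PP(f)=O(\PP(F)+\log S).\]
\end{enumerate}
\end{thm}

To compute $F$, run a protocol for $f$ and the protocol for $\Val$ side by side. Our main application is the following.

\begin{thm}\label{thm:sep}
For infinitely many $n$ there is a total function $F:\zo^n\times\zo^n\to\zo$ such that
\[\sfR^{\|,*}(F)=O(\log n),\qquad \post(F)=n^{\Omega(1)}.\]
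The upper bound uses $O(\log n)$ EPR pairs. Hence $\sfR(F)$, $\MA(F)$ and $\MA(1-F)$ are all $n^{\Omega(1)}$.
\end{thm}

The players only apply local phases and Hadamard gates and measure, and the referee is classical. Alice can also prepare the EPR pairs herself and send Bob his halves. So $\sfQ^1(F)=O(\log n)$, and the product assumption in~\cite{BJL23} cannot be traded for totality.

The assumption on the promise size costs little, because an efficient protocol supplies its own circuit.

\begin{cor}\label{cor:any}
Let $f$ be any partial Boolean function on $n$-bit inputs. Let $\cP$ be a bounded-error protocol for $f$ of cost $q$, classical or quantum, with or without entanglement. There is a total function $F$ on $\poly(2^q,n)$ bits that is computed by $O(1)$ parallel runs of $\cP$ and a simultaneous public-coin check of $O(q+\log n)$ bits, and that satisfies $\post(f)=O(\post(F)+q+\log n)$.
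\end{cor}

\begin{cor}\label{cor:am}
For infinitely many $n$ there is a total Boolean function $F$ on $n$-bit inputs with $\AM(F)=O(\log n)$ and $\PP(F)=n^{\Omega(1)}$.
\end{cor}

Theorem~\ref{thm:main} preserves lower bounds on $\post$ and $\PP$. We do not prove that it preserves every lower bound on $\sfR$. We make no attempt to optimize the exponents, and we leave open the case of simultaneous quantum messages without entanglement.

\subsection*{Proof overview}

We append to the input a certificate that \emph{the promise holds}. The players must be able to reject every incorrect certificate, even one that is wrong in a single symbol. At the same time, a correct certificate must not help them find $f(x,y)$.

The certificate is a tuple $P$ of univariate polynomials satisfying five polynomial identities, in the style of algebraic PCPs~\cite{BS08}. The identities can be tested at one random point. We make $P$ zero-knowledge, in the spirit of~\cite{KPT97}: its residue modulo any polynomial of low degree can be simulated from a short function of $x$ and a short function of $y$. For this we secret-share the wires of the circuit, following Ishai, Sahai and Wagner~\cite{ISW03}, enforce each equation with a random flow on a grid, and mask the interpolating polynomials as in~\cite{BCGV16}.

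The main issue is how to split $P$ between the players. With additive shares they could cheaply compute any linear functional of $P$, and some of these reveal the answer. We use \emph{multiplicative} shares instead. Each polynomial in $P$ is $\sum_l a_lb_l$, where Alice holds the polynomials $a_l$, Bob holds the polynomials $b_l$, and the sum has constantly many terms. Every pair of inputs then defines polynomials of bounded degree, so soundness needs no promise. Values at a point remain cheap, whereas a general linear functional becomes a long inner product.

The heart of the proof is that residues of low degree are essentially all that a large rectangle can see. This is an algebraic version of the theorem that rectangles are nonnegative juntas~\cite{GLMWZ16}, and it uses the density-restoring partitions of~\cite{GPW17}. Sets of coordinates are replaced by polynomial moduli. A new feature is that fixing both shares modulo $D$ makes the product linear in each share modulo $D^2$, and this leakage has to be paid for. The result can be seen as a partial converse of the transfer from communication to algebraic queries in~\cite{AW09}.

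For Theorem~\ref{thm:sep} we apply Theorem~\ref{thm:main} to a version of Forrelation~\cite{Aar10}, distributed by XOR as in~\cite{GRT21}. Entangled players solve it by Fourier sampling, as in~\cite{BCT99}.

\subsection*{Organization}

Section~\ref{sec:prelim} collects definitions and facts. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:sep} proves Theorem~\ref{thm:sep}, and Section~\ref{sec:cor} proves the two corollaries.

\section{Preliminary}\label{sec:prelim}

\subsection*{Communication complexity}

Logarithms are to base $2$. For a partial function $f$, let $\dom f$ be the set of pairs on which it is defined. Bounded error means error at most $1/3$ on every pair in $\dom f$. Classical protocols may use public coins.

\begin{defn}
$\post(f)$ is the least $c$ for which there is a two-way randomized protocol with at most $c$ bits of communication, whose transcript and public coins determine an output $0$, $1$ or ``abort'', such that on every pair in $\dom f$
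\[\Pr[\text{correct}]\ge\max\{2^{-c},\,2\Pr[\text{wrong}]\}.\]
Aborting counts as neither correct nor wrong.
\end{defn}

\begin{defn}
$\PP(f)=\log(1/\disc f)$, where
\[\disc f=\min_{\lambda}\max_{R}\Big|\sum_{(x,y)\in R}\lambda(x,y)(-1)^{f(x,y)}\Big|.\]
Here $\lambda$ ranges over distributions on $\dom f$, and $R$ over rectangles.
\end{defn}

For $n$-bit inputs both measures are at most $n+1$. Neither measure decreases when $f$ is extended to a larger domain.

In a Merlin--Arthur protocol, a prover sends both players a proof, which they verify with a randomized protocol. In an Arthur--Merlin protocol, the prover sees the public coins first. On $1$-inputs some prover is accepted with probability at least $2/3$. On $0$-inputs no prover is accepted with probability above $1/3$. The costs $\MA(f)$ and $\AM(f)$ count both proof and communication.

\begin{fact}\label{fact:ma}
$\post(f)=\post(1-f)$, $\post(f)\le\sfR(f)+1$, and $\post(f)=O(\MA(f)^2+1)$.
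\end{fact}
\begin{proof}
Only the last claim needs an argument. Let $c=\MA(f)$. Repeat the verification $O(c+1)$ times, so that each fixed proof is judged with error at most $2^{-c-4}$, and guess the proof at random. The guess is accepted with probability at least $2^{-c-1}$ on $1$-inputs and at most $2^{-c-4}$ on $0$-inputs. With probability $1/2$, run this test and output $1$ if it accepts. Otherwise, output $0$ with probability $2^{-c-3}$. In all other cases abort.
\end{proof}

\begin{fact}[\cite{LS09}]\label{fact:ls}
The acceptance probability of a protocol of cost $q$, even a quantum one with entanglement, has the form $\langle u_x,v_y\rangle$ for real vectors of norm $2^{O(q)}$.
\end{fact}

\begin{fact}[\cite{Kla11}]\label{fact:klauck}
There is a partial function $g$ on $n$-bit inputs with $\AM(g)=O(\log n)$ and $\PP(g)=n^{\Omega(1)}$.
\end{fact}

\subsection*{Polynomials and Fourier analysis}

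Let $p$ be a prime, $\F=\F_p$, and $\chi(a)=e^{2\pi i a/p}$. Let $V_k$ be the space of homogeneous forms of degree $k$ over $\F$ in the variables $T_0,T$, with $V_k=0$ for $k<0$. Setting $T_0=1$ identifies $V_k$ with the polynomials of degree at most $k$.

A \emph{modulus} is a nonzero form, taken up to scalars. There are at most $2p^d$ moduli of degree $d$. If $D$ has degree $d$, the \emph{residue} of $a\in V_k$ modulo $D$ is its class in $V_k/DV_{k-d}$. This quotient has dimension $\min\{d,k+1\}$. Residues of tuples are taken entry by entry.

The following fact goes back to Sylvester.

\begin{fact}\label{fact:syl}
For every linear functional $W$ on $V_{2k}$ there is a modulus $E$ of degree $j\le k+1$ such that $W$ vanishes on $EV_{2k-j}$ and $(a,b)\mapsto W(ab)$ is a nondegenerate bilinear form on $V_k/EV_{k-j}$. We call $j$ the \emph{rank} of $W$. Only $W=0$ has rank $0$, and at most $p^{3j}$ functionals have rank $j$.
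\end{fact}
\begin{proof}
Take $E$ of least degree $j$ with $W(EV_{2k-j})=0$. For $j=k+1$ this imposes $k$ linear conditions on $k+2$ coefficients, so $j\le k+1$.

Suppose that $a\in V_k$ is not divisible by $E$ and that $W(aV_k)=0$. Then $G=\gcd(a,E)$ has degree $g<j$. Coprime forms of degrees $r$ and $r'$ generate all forms of degree at least $r+r'-1$. Applying this to $a/G$ and $E/G$ gives $aV_k+EV_{2k-j}=GV_{2k-g}$. So $W$ vanishes on $GV_{2k-g}$, contradicting the minimality of $j$.

For $j\ge1$ there are at most $2p^j$ choices of $E$, and $p^j$ functionals for each.
\end{proof}

\begin{fact}[Lindsey's lemma]\label{fact:lind}
Let $\va,\vb$ be independent random variables. Let $\bar a,\bar b\in\F^r$ be functions of $\va$ and $\vb$ respectively, each taking every value with probability at most $\theta$. For every nondegenerate bilinear form $\beta$ and all functions $\phi,\psi$ of absolute value at most $1$,
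\[\big|\E\,\phi(\va)\psi(\vb)\chi(\beta(\bar a,\bar b))\big|\le p^{r/2}\theta.\]
\end{fact}

\begin{fact}[Hypercontractivity, see~\cite{OD14}]\label{fact:hyp}
If $A\subseteq\{\pm1\}^n$ has density $\alpha$ and $0\le\delta\le1$, then $\sum_I\delta^{|I|}\widehat{1_A}(I)^2\le\alpha^{2/(1+\delta)}$.
\end{fact}

\section{Promise removal proof}\label{sec:main}

We recall the claim, in brief, and then prove it.

\begin{rethmA}
Every $f$ of promise size $S$ has a validity predicate $\Val$ that implies the promise and has a simultaneous protocol of cost $O(\log S)$. The associated total function $F$ satisfies $\post(f)=O(\post(F)+\log S)$ and $\PP(f)=O(\PP(F)+\log S)$.
\end{rethmA}

We may assume that the circuit $C$ consists of NAND gates and has at most $S$ wires, inputs included. Put $M=50S$. The prime $p$ will be chosen in Section~\ref{sec:cert}.

\subsection{Local constraints that hide the computation}

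\begin{lem}\label{lem:local}
There are $G=O(SM^3)$ constraints in $m=O(SM^3)$ variables $w\in\F^m$, of the form
\begin{equation}\label{eq:con}
L_{g,1}(w)L_{g,2}(w)-L_{g,3}(w)=\gamma_g(x)+\gamma'_g(y),
\end{equation}
where the $L_{g,r}$ are linear forms and each constraint involves at most six variables. The numbers $G,m\ge M$ do not depend on $p$, and the following hold.
\begin{enumerate}
\item If the system has a solution, then $(x,y)\in\dom f$.
\item For each $(x,y)\in\dom f$ there is a random solution $w$ with the following property. For every set $I$ of fewer than $M/2$ variables, the distribution of $w_I$ depends only on at most $|I|$ bits of $(u(x),v(y))$, at positions determined by $I$.
\end{enumerate}
\end{lem}
\begin{proof}
Write the value of each wire as a sum of $M$ variables, its \emph{shares}. Impose the following equations on the wire values: each input wire equals its input bit, $\xi=1-\xi'\xi''$ at each gate, and the output wire equals $1$. They are solvable exactly when $(x,y)\in\dom f$.

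After expanding in the shares and padding with zeros, each equation reads $\sum_{j=1}^{K}\theta_j=0$ with $K=M^2+M+1$. Up to sign, each term $\theta_j$ is a constant, an input bit, a share, or a product of two shares.

For each equation take the grid graph on $[K]\times[M]$, with rows indexed by $[K]$. Orient its edges and give each edge a new variable. Require the net outflow to be $\theta_j$ at the vertex $(j,1)$ and to be $0$ at all other vertices. These requirements are our constraints, and they have the form~\eqref{eq:con}. The constraints of one grid are solvable exactly when $\sum_j\theta_j=0$. This proves the first claim.

For the second claim, share the true wire values uniformly at random. Then choose a uniformly random feasible flow on each grid, independently. Call a row \emph{touched} if one of the edges inside it belongs to $I$. The shares in $I$ and the shares in the terms of touched rows number at most $2|I|<M$. They are therefore independent and uniform. The terms of touched rows also involve at most $|I|$ input bits.

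Take two pairs in $\dom f$ that agree on these input bits, and couple their sharings to agree on these shares. In each grid, the difference of the two vectors $(\theta_j)_j$ sums to zero and vanishes on touched rows. Since $|I|<M$, some column contains no edge of $I$, and this column connects all untouched rows. Hence the difference is the net outflow of a flow that avoids $I$. Adding this flow is a bijection between the two sets of feasible flows, and it preserves $w_I$.
\end{proof}

\subsection{The polynomial certificate}\label{sec:cert}

Let $h=Gm$ and $k=3h$, and fix a prime $p\in[1300h,2600h]$. Then $\log p=O(\log S)$. Let $H=\{0,\dots,h-1\}\subseteq\F$ and $Z(T)=\prod_{\tau\in H}(T-\tau)$.

Number the constraints and the variables from $0$, and write each $\tau\in H$ as $gm+i$ with $0\le i<m$. Define polynomials of degree less than $h$ by their values on $H$:
\begin{gather*}
c_0(\tau)=1[g>0],\qquad c_r(\tau)=\text{the coefficient of $w_i$ in $L_{g,r}$}\quad(r=1,2,3),\\
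c_4(\tau)=1[i>0],\qquad c_5(\tau)=1[i=m-1],\\
X_x(\tau)=c_5(\tau)\gamma_g(x),\qquad Y_y(\tau)=c_5(\tau)\gamma'_g(y).
\end{gather*}
Let $s=9$. For $P=(P_0,\dots,P_8)\in V_{2k}^s$, viewed as univariate polynomials, set
\begin{align*}
\Phi_0(T)&=c_0(T)\big(P_0(T)-P_0(T-m)\big),\\
\Phi_r(T)&=P_r(T)-c_4(T)P_r(T-1)-c_r(T)P_0(T)\qquad(r=1,2,3),\\
\Phi_4(T)&=c_5(T)\big(P_1(T)P_2(T)-P_3(T)\big)-X_x(T)-Y_y(T).
\end{align*}
We call $P$ a \emph{certificate for $(x,y)$} if $\Phi_r=ZP_{4+r}$ for $r=0,\dots,4$.

\begin{lem}\label{lem:cert}
If $(x,y)$ has a certificate, then $(x,y)\in\dom f$. Conversely, each $(x,y)\in\dom f$ has a random certificate $P_{xy}$ with the following property. For every modulus $D$ of degree $d\le S$ there are functions $\sigma_D$ on $\X$ and $\sigma'_D$ on $\Y$, each taking $p^{O(d)}$ values, such that the distribution of $P_{xy}\bmod D^2$ depends only on $(\sigma_D(x),\sigma'_D(y))$.
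\end{lem}
\begin{proof}
The polynomials $\Phi_0,\dots,\Phi_3$ vanish on $H$ exactly when there is a vector $w$ with
\begin{equation}\label{eq:table}
P_0(gm+i)=w_i,\qquad P_r(gm+i)=\sum_{i'\le i}c_r(gm+i')\,w_{i'}\quad(r=1,2,3).
\end{equation}
In that case $\Phi_4$ vanishes on $H$ exactly when $w$ solves~\eqref{eq:con}. This proves the first claim.

Now let $w$ be the random solution from Lemma~\ref{lem:local}. For $r\le3$, let $P_r$ be the interpolant of degree less than $h$ of the values~\eqref{eq:table}, plus $Z$ times an independent uniform polynomial of degree less than $M$. Set $P_{4+r}=\Phi_r/Z$ for $0\le r\le4$. All nine polynomials have degree less than $4h\le 2k-2d$. As forms of degree $2k$ they are therefore divisible by $T_0^{2d}$. So we may discard the factors $T_0$ of $D$ and treat $D$ as a univariate polynomial of degree at most $d$.

Since $Z$ is squarefree, $Z=Z_1Z_2$ where $Z_1$ divides $D$ and $Z_2$ is coprime to $D$. The residue $\Phi_r\bmod D^3$ determines $Z_2P_{4+r}\bmod D^2$, and hence $P_{4+r}\bmod D^2$. Thus $P_{xy}\bmod D^2$ is a function of $X_x\bmod D^3$, of $Y_y\bmod D^3$, and of the residues of $P_0,\dots,P_3$ modulo
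\[E(T)=\big(D(T)D(T+1)D(T+m)\big)^3.\]
We have $\deg E\le9d\le M$. So, given $w$, the residues $P_r\bmod E$ for $r\le3$ are independent and uniform subject to their values at the roots of $E$ in $H$.

There are at most $3d$ such roots, and the values~\eqref{eq:table} at each involve at most seven variables. As $21d<M/2$, Lemma~\ref{lem:local} shows that the joint distribution of these values depends on at most $21d$ input bits. Let $\sigma_D(x)$ consist of $X_x\bmod D^3$ and those of these bits that lie in $u(x)$. Define $\sigma'_D(y)$ in the same way.
\end{proof}

\subsection{Sharing the certificate}

Let $\ell=8(4s+2)=304$ and $\cA=V_k^{s\times\ell}$. Let $\mu$ be the uniform measure on $\cA$. For $\va,\vb\in\cA$ define
\[\va*\vb=\Big(\sum_{l=1}^{\ell}a_{i,l}\,b_{i,l}\Big)_{0\le i<s}\in V_{2k}^s.\]
Set $\Val((x,\va),(y,\vb))=1$ if $\va*\vb$ is a certificate for $(x,y)$, and $\Val=0$ otherwise. Item~1 of Theorem~\ref{thm:main} follows from Lemma~\ref{lem:cert}.

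For item~2, the public coins choose $\zeta\in\F$ uniformly from a fixed set of size $2^{\lfloor\log p\rfloor}\ge650h$. Alice sends $X_x(\zeta)$ and the values of all her polynomials at $\zeta$, $\zeta-1$ and $\zeta-m$. Bob sends the same data for $Y_y$ and his polynomials. The referee checks the five identities at $\zeta$. Each identity has degree at most $13h$, so a false one passes with probability at most $1/50$.

It remains to prove item~3. We begin by analyzing the operation $*$ on rectangles.

\begin{defn}
Let $D$ be a modulus of degree $d\le k+1$. A nonempty set $A\subseteq\cA$ is \emph{$D$-dense} if two conditions hold. First, all its elements have the same residue modulo $D$. Second, for every modulus $E$ of degree $e\le k+1-d$, each residue modulo $DE$ is taken by at most a $p^{-(s\ell-\ell/4)e}$ fraction of $A$.
\end{defn}

For a functional $W=(W_0,\dots,W_{s-1})$ on $V_{2k}^s$, let $J(W)$ be the sum of the ranks of its components. By Fact~\ref{fact:syl}, at most $s^Jp^{3J}\le p^{4J}$ functionals have $J(W)=J$. Put $\delta=1/1000$ and $r(d)=\min\{2d,2k+1\}$.

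\begin{lem}\label{lem:unif}
Let $A,B$ be $D$-dense, where $D$ has degree $d$. Suppose that $\va*\vb\bmod D^2$ takes a single value $z$ on $A\times B$. Then for uniform $(\va,\vb)\in A\times B$ and every $P\in V_{2k}^s$ with residue $z$,
\[\Pr[\va*\vb=P]=(1\pm\delta)\,p^{-s(2k+1-r(d))}.\]
\end{lem}
\begin{proof}
The case $d=k+1$ is trivial, so let $k'=k-d\ge0$. Write
\[\va=\alpha+D\va',\qquad \vb=\beta+D\vb',\qquad \va*\vb=P^{\circ}+D^2U,\]
where $\alpha,\beta,P^{\circ}$ are fixed and $U\in V_{2k'}^s$. We show that $U$ is nearly uniform.

Let $W\ne0$ be a functional on $V_{2k'}^s$, and let $J=J(W)$. Extend the map $D^2U\mapsto W(U)$ linearly to $V_{2k}^s$. Expanding $\va*\vb$ then shows that $W(U)$ is the sum of $W(\va'*\vb')$, a function of $\va$, and a function of $\vb$.

Let $E_i$ be the modulus that Fact~\ref{fact:syl} assigns to $W_i$. Then $W(\va'*\vb')$ is a nondegenerate bilinear form in the vectors
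\[\bar a=(a'_{i,l}\bmod E_i)_{i,l},\qquad \bar b=(b'_{i,l}\bmod E_i)_{i,l},\]
which lie in a space of dimension $\ell J$.

Let $E=\prod_iE_i$ if $J\le k'+1$, and otherwise let $E$ be any modulus of degree $k'+1$. In both cases $e=\deg E\le J$. The vector $\bar a$ is the image of $\va'\bmod E$ under a linear surjection from a space of dimension $s\ell e$. By density, each value of $\bar a$ has probability at most
\[p^{s\ell e-\ell J}\,p^{-(s\ell-\ell/4)e}\le p^{-3\ell J/4}.\]
The same holds for $\bar b$. Fact~\ref{fact:lind} gives $|\E\chi(W(U))|\le p^{-\ell J/4}$. The sum of these bounds over $W\ne0$ is at most $\sum_{J\ge1}p^{(4-\ell/4)J}\le\delta$. Fourier inversion completes the proof.
\end{proof}

The next lemma cuts an arbitrary rectangle into pieces of this kind. It is essential that each player's piece depends only on that player's own set, since the two sets will depend on $x$ and on $y$ respectively.

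\begin{lem}\label{lem:part}
There is a set of labels $\pi$, each determining a modulus $D_\pi$ of degree $d_\pi\le k+1$ and a residue $z_\pi$ modulo $D_\pi^2$. Every rectangle $A\times B\subseteq\cA^2$ is partitioned into possibly empty rectangles $A^\pi\times B^\pi$, and the following hold.
\begin{enumerate}
\item $A^\pi$ depends only on $A$ and $\pi$, and $B^\pi$ depends only on $B$ and $\pi$.
\item If $A^\pi\times B^\pi$ is nonempty, then both sides are $D_\pi$-dense and $\va*\vb\equiv z_\pi\pmod{D_\pi^2}$ on it.
\item For $1\le t\le k$, at most $p^{O(t)}$ labels have $d_\pi\le t$.
\item $\sum_\pi\mu(A^\pi)\mu(B^\pi)\,p^{(2s+1)d_\pi}\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
The labels are the transcripts of a deterministic protocol. Alice knows $A$ and an element $\va\in A$, and Bob knows $B$ and an element $\vb\in B$. After each announcement, the speaker restricts their set to the elements consistent with it. This gives item~1.

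Fix a representative in $\cA$ for every residue. At the start of each round there is a public modulus $D$ of degree $d$, initially $D=1$. The representatives $\alpha,\beta$ of $\va,\vb$ modulo $D$ are public, and so are $\va*\beta$ and $\alpha*\vb$ modulo $D^2$. Since $(\va-\alpha)*(\vb-\beta)$ is divisible by $D^2$, the residue $\va*\vb\bmod D^2$ is public too. A round has three steps.

\emph{Step 1.} Alice partitions her set greedily. While elements remain, she chooses a modulus $E$ of maximal degree $e\le k+1-d$ for which some residue modulo $DE$ is taken by at least a $p^{-(s\ell-\ell/4)e}$ fraction of the remaining elements. She removes the elements with that residue as one part. Degree $e=0$ always qualifies, and it removes everything that remains. By maximality, each part is $DE$-dense. She announces $E$ and the residue for the part containing $\va$. Bob does the same, announcing $E'$ of degree $e'$. If $e=e'=0$, the protocol stops, and item~2 holds.

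\emph{Step 2.} Let $D'=DEE'$ if this has degree at most $k+1$, and otherwise let $D'=DT_0^{k+1-d}$. Put $\Delta=\deg D'-d$, so that $1\le\Delta\le e+e'$. The players announce their residues modulo $D'$, with representatives $\alpha',\beta'$.

\emph{Step 3.} Alice announces $\va*\beta'\bmod D'^2$, and Bob announces $\alpha'*\vb\bmod D'^2$. Note that
\[\va*\beta'\equiv\va*\beta+\alpha*(\beta'-\beta)\pmod{D^2},\]
and the right side is already public. So Alice's announcement has at most $p^{2s\Delta}$ possible values, and likewise Bob's. The next round starts with the modulus $D'$.

The degree increases in every round but the last, so the protocol terminates. A round that raises the degree by $\Delta$ without exceeding $k$ has $p^{O(\Delta)}$ possible transcripts. This gives item~3.

For item~4, suppose that a set $A$ is fixed modulo a modulus of degree $d$, and put
\[\phi(A,d)=\big(\mu(A)\,p^{-s\ell d}\big)^{1/2}\ge\mu(A).\]
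We follow $\phi$ through one round.

In Step 1, let $\eta_i$ be the fraction of $A$ that remains just before the part $A_i$ is removed, and let $e_i$ be the degree chosen for that part. Then $\eta_i-\eta_{i+1}\ge\eta_i\,p^{-(s\ell-\ell/4)e_i}$. Therefore
\[\sum_i\phi(A_i,d+e_i)\,p^{\ell e_i/8}\le\phi(A,d)\sum_i\frac{\eta_i-\eta_{i+1}}{\sqrt{\eta_i}}\le2\phi(A,d).\]
Step 2 splits a part into at most $p^{s\ell(d+\Delta-e)}$ sets and raises its degree to $d+\Delta$. By the Cauchy--Schwarz inequality, the sum of $\phi$ does not increase. By the same inequality, Step 3 multiplies the sum by at most $p^{s\Delta}$. The same bounds hold for Bob.

Give each node of the protocol tree, at the start of a round, the potential $\Psi=\phi(A,d)\phi(B,d)\,p^{(2s+1)d}$. We have $e+e'\ge\Delta\ge1$ and $\ell/8-2s=2s+2$. So the nodes reached after one more full round have total potential at most $4\Psi/p\le\Psi/2$. At most one leaf is reached by stopping in this round, and its potential is at most $\Psi$. The root has potential at most $1$, so the leaves have total potential at most $\sum_{i\ge0}2^{-i}=2$.
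\end{proof}

\subsection{Transferring the lower bounds}

For $(x,y)\in\dom f$ define a measure on $\cA^2$ by
\[\nu_{xy}(\va,\vb)=\mu(\va)\mu(\vb)\,p^{s(2k+1)}\Pr[P_{xy}=\va*\vb].\]
By Lemma~\ref{lem:unif} with $D=1$ and $A=B=\cA$, its total mass is $1\pm\delta$. On its support $F((x,\va),(y,\vb))=f(x,y)$.

A rectangle $R$ in the input space of $F$ is given by sets $A_x,B_y\subseteq\cA$. We write $\nu_{xy}(R)=\nu_{xy}(A_x\times B_y)$.

A \emph{combination of weight $\Omega$} is a function $\sum_j\omega_j\,\phi_j(x)\psi_j(y)$ with $\sum_j|\omega_j|\le\Omega$ and $|\phi_j|,|\psi_j|\le1$. It is \emph{positive} if all $\omega_j,\phi_j,\psi_j$ are nonnegative. Summing over the values of $\sigma_D$ and $\sigma'_D$ in Lemma~\ref{lem:cert} gives the following.

\begin{quote}
$(\dagger)$ If $\deg D\le t\le S$ and $|\kappa|\le1$, then $\E\,\kappa(P_{xy}\bmod D^2)$ agrees on $\dom f$ with a combination of weight $p^{O(t)}$. The combination is positive if $\kappa\ge0$.
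\end{quote}

\begin{lem}\label{lem:rect}
For every rectangle $R$ and every integer $1\le t\le S$ there are combinations $L$ and $L'$ of weight $p^{O(t)}$, with $L$ positive, such that on $\dom f$
\[|\nu_{xy}(R)-L(x,y)|\le\delta L(x,y)+p^{-t},\qquad |\nu_{xy}(R)-L'(x,y)|\le p^{-t}.\]
\end{lem}
\begin{proof}
Partition $A_x\times B_y$ by Lemma~\ref{lem:part}. By Lemma~\ref{lem:unif},
\[\nu_{xy}(A_x^\pi\times B_y^\pi)=(1\pm\delta)\,\mu(A_x^\pi)\,\mu(B_y^\pi)\,p^{s\,r(d_\pi)}\,\Pr\big[P_{xy}\equiv z_\pi \bmod D_\pi^2\big].\]
Since $r(d)\le2d$, item~4 of Lemma~\ref{lem:part} shows that the labels with $d_\pi>t$ contribute at most $2(1+\delta)p^{-t-1}\le p^{-t}$. Let $L$ be the sum of the right sides over the remaining labels, without the factor $1\pm\delta$. By items~1 and~3 of Lemma~\ref{lem:part} and by $(\dagger)$, it is a positive combination of weight $p^{O(t)}$.

For $L'$, expand in characters:
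\[\nu_{xy}(R)=\sum_W\E\,\chi(-W(P_{xy}))\cdot\E_{\va,\vb\sim\mu}\big[1_{A_x}(\va)\,1_{B_y}(\vb)\,\chi(W(\va*\vb))\big].\]
By Facts~\ref{fact:syl} and~\ref{fact:lind}, the second factor has absolute value at most $p^{-\ell J(W)/2}$. So the terms with $J(W)>t$ contribute at most $\sum_{J>t}p^{(4-\ell/2)J}\le p^{-t}$.

There are $p^{O(t)}$ other terms. In each of them, $W(P)$ is determined by $P$ modulo $\prod_iE_i$, a modulus of degree at most $t$. So $(\dagger)$ applies to the first factor. The second factor is a combination of weight $1$. Let $L'$ be the sum of these terms.
\end{proof}

\begin{proof}[Proof of item 3 of Theorem~\ref{thm:main}]
\emph{Postselection.} Take a protocol witnessing $\post(F)=c$. If $c>S$ there is nothing to prove, since $\post(f)\le S+1$. Otherwise put $t=\lceil(2c+10)/\log p\rceil\le S$.

For $o\in\zo$, let $q_o(x,y)$ be the probability of output $o$, integrated against $\nu_{xy}$. If $f(x,y)=o$, then
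\[q_o\ge(1-\delta)2^{-c},\qquad q_o\ge2q_{1-o}.\]
For fixed coins, each output corresponds to at most $2^c$ disjoint rectangles. Apply Lemma~\ref{lem:rect} to each of them and average over the coins. This gives positive combinations $L_0,L_1$ of weight $\Omega=2^{O(c+\log S)}$ with
\[|q_o-L_o|\le\delta L_o+2^{-c-10}.\]
Hence, if $f(x,y)=o$, then $L_o\ge2^{-c-1}$ and $L_o\ge1.9L_{1-o}$.

Consider the following protocol for $f$. The public coins select the $j$th term of $L_o$ with probability $\omega_j/(2\Omega)$, and abort with the remaining probability. Alice says ``yes'' with probability $\phi_j(x)$, and Bob with probability $\psi_j(y)$. If both say yes, the output is $o$, and otherwise they abort. The output is $o$ with probability $L_o/(2\Omega)$.

Run this twice, and abort unless both runs give the same bit. The correct output is now at least $1.9^2>2$ times as likely as the wrong one, and it has probability $2^{-O(c+\log S)}$. So $\post(f)=O(c+\log S)$.

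\emph{Discrepancy.} Let $\lambda$ attain $\disc f$. Under $\lambda$, the correlation of $(-1)^f$ with a combination of weight $\Omega$ is $O(\Omega\disc f)$. The measure $\lambda(x,y)\nu_{xy}(\va,\vb)$ has mass at least $1/2$ and is supported where $F=f$. Normalizing it and using $L'$, we get, for an absolute constant $C_0$ and all $1\le t\le S$,
\[\disc F\le2\big(p^{C_0t}\disc f+p^{-t}\big).\]
Take $t=\lfloor\PP(f)/((C_0+1)\log p)\rfloor\le S$. If $t=0$, then $\PP(f)=O(\log S)$. Otherwise $\disc F\le4p^{-t}$, which gives $\PP(f)=O(\PP(F)+\log S)$.
\end{proof}

\section{Separation proof}\label{sec:sep}

We now prove the following.

\begin{rethmB}
There are total Boolean functions $F$ on $n$-bit inputs with $\sfR^{\|,*}(F)=O(\log n)$, using $O(\log n)$ EPR pairs, and $\post(F)=n^{\Omega(1)}$.
\end{rethmB}

Let $N=2^r$ with $r$ even and large. On $\F_2^r$ let $Q(\xi)=\xi_1\xi_2+\dots+\xi_{r-1}\xi_r$. The matrix $K_{ij}=(-1)^{Q(i+j)}/\sqrt N$, indexed by $\F_2^r$, is symmetric and orthogonal.

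The players receive $x,y\in\{\pm1\}^{2N}$, indexed by $\F_2\times\F_2^r$. Let $z=(z^0,z^1)$ be their entrywise product, and put
\[\Gamma(z)=\frac1N\langle z^0,Kz^1\rangle.\]
Define $f(x,y)=1$ if $\Gamma(z)\ge1/16$ and $f(x,y)=0$ if $\Gamma(z)\le1/32$. The promise size is $\poly(N)$.

\begin{lem}\label{lem:upper}
There is a simultaneous protocol for $f$ with error $1/100$ that uses $O(\log N)$ classical bits and $O(\log N)$ EPR pairs.
\end{lem}
\begin{proof}
The players share $r+1$ EPR pairs. Each applies their input as a diagonal phase, applies Hadamard gates, measures, and sends the outcome. The sum of the two outcomes equals $(o,\xi)\in\F_2\times\F_2^r$ with probability
\[\tfrac14\big(\hat z^0(\xi)+(-1)^o\hat z^1(\xi)\big)^2,\qquad\text{where }\hat z^o(\xi)=\frac1N\sum_iz^o_i(-1)^{i\cdot\xi}.\]
The referee computes the sign $(-1)^{o+Q(\xi)}$. Its expectation is $\sum_\xi(-1)^{Q(\xi)}\hat z^0(\xi)\hat z^1(\xi)$. This equals $\Gamma(z)$, because $\sum_\xi(-1)^{Q(\xi)+i\cdot\xi}=\sqrt N(-1)^{Q(i)}$. A constant number of parallel repetitions suffices.
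\end{proof}

\begin{lem}\label{lem:lower}
$\post(f)=\Omega(N^{1/4})$.
\end{lem}
\begin{proof}
Let $\lambda_0$ be uniform on pairs $(x,y)$. To sample from $\lambda_1$, take a standard Gaussian vector $g\in\mathbb R^N$. Choose the entries of $z$ independently, with mean vectors $\bar z^0=\frac12\sin g$ and $\bar z^1=\frac12\sin(Kg)$, where the sine acts entrywise. Choose $x$ uniformly, and let $y$ be the entrywise product of $x$ and $z$.

\emph{The promise.} Hoeffding's inequality gives $f=0$ with probability $1-e^{-\Omega(N)}$ under $\lambda_0$. Under $\lambda_1$, write
\[N\Gamma(z)=\langle z^0-\bar z^0,Kz^1\rangle+\langle\bar z^0,K(z^1-\bar z^1)\rangle+\langle\bar z^0,K\bar z^1\rangle.\]
By Hoeffding's inequality, each of the first two terms is at most $N/200$ in absolute value, except with probability $e^{-\Omega(N)}$. The third term is an $O(\sqrt N)$-Lipschitz function of $g$. Its mean is $\frac1{4e}\sum_{i,j}K_{ij}\sinh K_{ij}\ge0.09N$. By Gaussian concentration, $f=1$ with probability $1-e^{-\Omega(N)}$ under $\lambda_1$.

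\emph{Moments.} Let $I=I_0\sqcup I_1$ be a set of $j\ge1$ coordinates, split between the two halves, and let $z_I$ be the product of these entries. Clearly $|\E_{\lambda_1}z_I|\le2^{-j}$. Writing each sine in terms of complex exponentials gives
\[|\E_{\lambda_1}z_I|=2^{-j}e^{-j/2}\Big|\E_{\epsilon\in\{\pm1\}^I}\big[\epsilon_I\,e^{-b(\epsilon)}\big]\Big|,\qquad b(\epsilon)=\sum_{i\in I_0,\,i'\in I_1}K_{ii'}\epsilon_i\epsilon_{i'}.\]
Here $|b|\le j^2/(4\sqrt N)$, and the powers $b^e$ with $2e<j$ are orthogonal to $\epsilon_I$. Expanding the exponential, we obtain
\begin{equation}\label{eq:mom}
|\E_{\lambda_1}z_I|\le(j/N^{1/4})^j\qquad\text{for }j\le N^{1/4}.
\end{equation}

\emph{Rectangles.} Let $c=N^{1/4}/100$. We claim that every rectangle $R=A\times B$ satisfies
\begin{equation}\label{eq:rect}
|\lambda_1(R)-\lambda_0(R)|\le0.1\,\lambda_0(R)+e^{-c}.
\end{equation}
Both distributions have uniform marginals, so we may assume that the densities $\alpha,\beta$ of $A,B$ are at least $e^{-c}$. We have
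\[\lambda_1(R)-\lambda_0(R)=\sum_{I\ne\emptyset}\widehat{1_A}(I)\,\widehat{1_B}(I)\,\E_{\lambda_1}z_I.\]
For $j\le2c$, Fact~\ref{fact:hyp} with parameter $j/(2c)$ gives $\sum_{|I|=j}\widehat{1_A}(I)^2\le\alpha^2(2ec/j)^j$, and likewise for $B$. By the Cauchy--Schwarz inequality and~\eqref{eq:mom}, these levels contribute at most
\[\alpha\beta\sum_{j\ge1}(2ec/N^{1/4})^j\le0.1\,\alpha\beta.\]
By Parseval's identity, the higher levels contribute at most $2^{-2c}\le e^{-c}$. This proves~\eqref{eq:rect}.

\emph{Conclusion.} Take a protocol witnessing $\post(f)=c_0$. Let $q_o$ and $q'_o$ be the probabilities of output $o$ under $\lambda_0$ and $\lambda_1$ respectively, and put $\epsilon_0=2^{c_0}e^{-c}$. By~\eqref{eq:rect}, $|q'_o-q_o|\le0.1q_o+\epsilon_0$. By correctness, $q_0\ge2^{-c_0-1}$, $q_0\ge2q_1-O(\epsilon_0)$ and $q'_1\ge2q'_0-O(\epsilon_0)$. Hence
\[1.8\,q_0-O(\epsilon_0)\le q'_1\le0.55\,q_0+O(\epsilon_0).\]
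So $2^{-c_0}=O(2^{c_0}e^{-c})$, that is, $c_0=\Omega(N^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Apply Theorem~\ref{thm:main} to $f$. Encode the inputs of $F$ as bit strings by reading each field element as an integer modulo $p$. Their length $n$ satisfies $N\le n\le\poly(N)$.

The players run the protocol of Lemma~\ref{lem:upper} and the protocol for $\Val$ together. They obtain the public coins by measuring $O(\log N)$ further EPR pairs. The referee outputs $1$ if both protocols accept.

If $\Val=0$, the second protocol rejects with probability at least $49/50$. If $\Val=1$, it always accepts and the promise holds, so the first protocol is correct with probability at least $99/100$. Thus $\sfR^{\|,*}(F)=O(\log n)$.

Lemma~\ref{lem:lower} and Theorem~\ref{thm:main} give $\post(F)=\Omega(N^{1/4})=n^{\Omega(1)}$. The remaining lower bounds follow from Fact~\ref{fact:ma}.
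\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
Apply the Johnson--Lindenstrauss lemma to the vectors in Fact~\ref{fact:ls}, and round the entries. This gives vectors $u(x),v(y)$, described by $\poly(2^q,n)$ bits, whose inner product is within $1/100$ of the acceptance probability of $\cP$ for every pair $(x,y)$.

Let $f'=1$ where this inner product is at least $0.6$, and $f'=0$ where it is at most $0.4$. Then $f'$ extends $f$ and has promise size $\poly(2^q,n)$. The majority of $O(1)$ runs of $\cP$ computes $f'$. Apply Theorem~\ref{thm:main} to $f'$, and use $\post(f)\le\post(f')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:am}]
Take $g$ from Fact~\ref{fact:klauck}. By Newman's sampling argument~\cite{New91}, we may assume that its Arthur--Merlin protocol chooses uniformly among $O(n)$ random strings, with completeness $0.6$ and soundness $0.4$. For each string, the pairs on which the prover can succeed form a union of $\poly(n)$ rectangles. Let $u(x)$ and $v(y)$ record membership in the sides of all these rectangles.

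Let $g'=1$ where the prover can succeed for at least a $0.6$ fraction of the strings, and $g'=0$ where this fraction is at most $0.4$. Then $g'$ extends $g$ and has promise size $\poly(n)$. Also $\AM(g')=O(\log n)$, by parallel repetition.

Apply Theorem~\ref{thm:main} to $g'$. Running the check for $\Val$ alongside the protocol for $g'$ gives $\AM(F)=O(\log n)$. Finally, $\PP(F)=\Omega(\PP(g'))-O(\log n)=n^{\Omega(1)}$, and the inputs of $F$ have length $\poly(n)$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Aar10} S. Aaronson. BQP and the polynomial hierarchy. STOC 2010.
\bibitem{ABK16} S. Aaronson, S. Ben-David and R. Kothari. Separations in query complexity using cheat sheets. STOC 2016.
\bibitem{AW09} S. Aaronson and A. Wigderson. Algebrization: a new barrier in complexity theory. \emph{ACM Trans. Comput. Theory} 1(1), 2009.
\bibitem{ADGG26} R. Anselm, M. Ding, D. Gilboa and S. Grewal. Optimal and verifiable quantum advantages in communication complexity. arXiv:2610.05585, 2026.
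\bibitem{AKLN26} R. Anselm, S. Kundu, O. Lalonde and A. Nayak. An exponential separation between entanglement-assisted and unassisted one-way quantum communication. arXiv:2610.02099, 2026.
\bibitem{ABB16} A. Anshu, A. Belovs, S. Ben-David, M. G\"o\"os, R. Jain, R. Kothari, T. Lee and M. Santha. Separations in communication complexity using cheat sheets and information complexity. FOCS 2016.
\bibitem{BCGV16} E. Ben-Sasson, A. Chiesa, A. Gabizon and M. Virza. Quasi-linear size zero knowledge from linear-algebraic PCPs. TCC 2016.
\bibitem{BS08} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.} 38(2), 2008.
\bibitem{BJL23} N. G. Boddu, R. Jain and H.-H. Lin. On relating one-way classical and quantum communication complexities. \emph{Quantum} 7:1010, 2023.
\bibitem{BBC19} D. Boneh, E. Boyle, H. Corrigan-Gibbs, N. Gilboa and Y. Ishai. Zero-knowledge proofs on secret-shared data via fully linear PCPs. CRYPTO 2019.
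\bibitem{BCT99} G. Brassard, R. Cleve and A. Tapp. Cost of exactly simulating quantum entanglement with classical communication. \emph{Phys. Rev. Lett.} 83, 1999.
\bibitem{Gav16} D. Gavinsky. Entangled simultaneity versus classical interactivity in communication complexity. STOC 2016.
\bibitem{Gav26a} D. Gavinsky. On the quantum communication complexity of total functions. arXiv:2608.18784, 2026.
\bibitem{Gav26b} D. Gavinsky. Asymptotic advantage of quantum one-way and SMP communication for total functions. arXiv:2611.07318, 2026.
\bibitem{GKKRW07} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz and R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. STOC 2007.
\bibitem{GMPY25} U. Girish, A. May, N. Parham and H. Yuen. Magic and communication complexity. Preprint, 2025.
\bibitem{GRT21} U. Girish, R. Raz and A. Tal. Quantum versus randomized communication complexity, with efficient players. ITCS 2021.
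\bibitem{GLMWZ16} M. G\"o\"os, S. Lovett, R. Meka, T. Watson and D. Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.} 45(5), 2016.
\bibitem{GPW17} M. G\"o\"os, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. FOCS 2017.
\bibitem{HL26} A. Hasegawa and F. Le Gall. Constant-round quantum advantage in communication complexity for total functions. arXiv:2608.19787, 2026.
\bibitem{ISW03} Y. Ishai, A. Sahai and D. Wagner. Private circuits: securing hardware against probing attacks. CRYPTO 2003.
\bibitem{KPT97} J. Kilian, E. Petrank and G. Tardos. Probabilistically checkable proofs with zero knowledge. STOC 1997.
\bibitem{KR11} B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. STOC 2011.
\bibitem{Kla11} H. Klauck. On Arthur Merlin games in communication complexity. CCC 2011.
\bibitem{LG26} F. Le Gall. Improved separations between quantum and classical communication complexity of total functions. arXiv:2609.16726, 2026.
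\bibitem{LS09} N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. \emph{Random Structures \& Algorithms} 34(3), 2009.
\bibitem{New91} I. Newman. Private vs.\ common random bits in communication complexity. \emph{Inform. Process. Lett.} 39(2), 1991.
\bibitem{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{Raz99} R. Raz. Exponential separation of quantum and classical communication complexity. STOC 1999.
\end{thebibliography}

\end{document}
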